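\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}\def\ZZ{{\mathbb Z}}\def\TT{{\mathbb T}}\def\NN{{\mathbb N}}
\def\EE{{\mathbb E}}\def\PP{{\mathbb P}}
\def\cA{{\mathcal A}}\def\cK{{\mathcal K}}\def\cP{{\mathcal P}}\def\cV{{\mathcal V}}
\def\htop{h_{\rm top}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Entropy rigidity and simultaneous linearization for conservative random diffeomorphisms}
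\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an entropy rigidity theorem for volume-preserving random walks on an arbitrary closed manifold. Under $C^1$-open gap conditions, which are required only on average, volume has maximal entropy if and only if the generators are simultaneously smoothly conjugate to affine maps of a torus or of a compact quotient of a simple Lie group. Neither an Anosov element nor an algebraic model is assumed, and zero Lyapunov exponents are allowed. On surfaces the hypothesis is that the walk and its inverse expand on average. We also obtain rigidity of the top Lyapunov exponent for conservative perturbations of strongly irreducible families of positive matrices on $\TT^d$, for every $d\ge2$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$ whose volume $m$ has total mass one. Let $\nu$ be a finitely supported probability measure on the group $\Diff^\infty(M,m)$ of volume-preserving diffeomorphisms. Write $\Gamma$ for the group generated by $\supp\nu$, and $\check\nu$ for the image of $\nu$ under inversion. A sequence $\omega=(\omega_i)_{i\ge0}$ of independent maps of law $\nu$ gives the random compositions $f^n_\omega=\omega_{n-1}\circ\cdots\circ\omega_0$. This random walk has Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d$ with respect to $m$, a metric entropy $h_m(\nu)$, and a topological entropy $\htop(\nu)\ge h_m(\nu)$.

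We ask when the two entropies agree. The prototype is Katok's theorem \cite{Ka}: the Liouville measure of a negatively curved surface has maximal entropy only if the curvature is constant. A proof of his conjecture in higher dimensions was recently announced in \cite{OA}. Holomorphic analogues were proved by Zdunik \cite{Zd} and by Cantat and Dupont \cite{CD}, and Cohen \cite{Co} asks for a random version on complex surfaces.

For smooth random walks, the known results compare the walk with a given model. Dolgopyat and Krikorian \cite{DK} linearized perturbations of random rotations whose exponents vanish. Brown and Shi \cite{BS}, building on \cite{SY,GKS}, linearized random expanding circle maps and certain random Anosov diffeomorphisms of tori whose exponents agree with the linear ones. Their theorem for non-commuting families concerns perturbations of automorphisms of $\TT^2$ with common stable and unstable cones. There the linear exponent equals $\htop(\nu)$, so this theorem is an instance of entropy rigidity. Its proof begins with the conjugacy given by structural stability.

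In this paper we show that conservative random walks are entropy rigid without uniform hyperbolicity and without a model given in advance. The topology of $M$ is part of the conclusion.

\subsection{Random diffeomorphisms of surfaces}

The measure $\nu$ is \emph{expanding on average} if there is $N$ such that $\EE\log|Df^N_\omega v|>0$ for every unit tangent vector $v$. This condition is $C^1$-open and does not restrict the surface; see \cite{Po,ES}.

\begin{Theorem}\label{thm:surface}
Let $d=2$, and suppose that $\nu$ and $\check\nu$ are expanding on average. Then $h_m(\nu)=\htop(\nu)$ if and only if there is a $C^\infty$ diffeomorphism $h\colon M\to\TT^2$ such that $h\circ f\circ h^{-1}$ is affine for every $f\in\supp\nu$.
\end{Theorem}

In particular $\lambda_1<\htop(\nu)$ for every such walk on a surface other than the torus.

\subsection{Random diffeomorphisms in higher dimensions}

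For a $k$-plane $V\subset T_xM$ and a diffeomorphism $f$, put
$$
\delta(f,V)=\big\|(D_xf|_V)^{-1}\big\|_{\rm op}\cdot\big\|D_xf\colon T_xM/V\to T_{fx}M/D_xf(V)\big\|_{\rm op}.
$$

\begin{Definition}
The measure $\nu$ has a \emph{gap in dimension $k$} if there is $N$ such that $\EE\log\delta(f^N_\omega,V)<0$ for every tangent $k$-plane $V$.
\end{Definition}

This is the $(d-k)$-gap of B\'enard and Zhang \cite{BZ}; closely related conditions appear in \cite{DDZ,BEFR}. It is $C^1$-open. On a surface it is the same as expansion on average, because $\delta(f,\RR v)=|Df\,v|^{-2}$ for a unit vector $v$.

\begin{Definition}
The walk is \emph{homogeneous} if there are a simply connected Lie group $H$, either $\RR^d$ or simple, a cocompact lattice $\Lambda\subset H$, and a $C^\infty$ diffeomorphism $h\colon M\to H/\Lambda$ such that for every $f\in\Gamma$,
$$
h\circ f\circ h^{-1}(g\Lambda)=g_f\,\tau_f(g)\Lambda
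$$
for some $g_f\in H$ and some automorphism $\tau_f$ of $H$ preserving $\Lambda$.
\end{Definition}

\begin{Theorem}\label{thm:higher}
Suppose that $\nu$ has gaps in dimensions $1,\dots,d-1$ and that $\check\nu$ has a gap in dimension $1$. Then $h_m(\nu)=\htop(\nu)$ if and only if the walk is homogeneous.
\end{Theorem}

\begin{Remark}\leavevmode
\begin{enumerate}
\item Both kinds of homogeneous space occur. By Lemma \ref{lem:linear}, the hypotheses hold for Zariski dense walks in $\SL(d,\ZZ)$ acting on $\TT^d$, for Zariski dense walks on compact quotients of $\SL(2,\RR)$, and for all their conservative $C^1$-small perturbations. Thus one numerical equality characterizes random walks of the type studied by Benoist and Quint \cite{BQ1}.
\item The measure $\nu$ may be symmetric. It then has no invariant expanding cone field, and it has a zero exponent when $d$ is odd.
\item Fewer gaps suffice; see Theorem \ref{thm:entropy}.
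\end{enumerate}
\end{Remark}

\subsection{Positive matrices on $\TT^d$}

When a cone is preserved, our method gives rigidity of a single Lyapunov exponent. A linear group is \emph{strongly irreducible} if it preserves no finite union of proper nonzero subspaces.

\begin{Theorem}\label{thm:positive}
Let $A_1,\dots,A_\ell\in\GL(d,\ZZ)$ have positive entries and generate a strongly irreducible group. Let $\nu_0=\sum p_i\delta_{A_i}$ be a probability measure with all $p_i>0$. If $f_i\in\Diff^\infty(\TT^d,{\rm Leb})$ is sufficiently $C^1$-close to $A_i$ and $\nu=\sum p_i\delta_{f_i}$, then
$$\lambda_1(\nu)\le\lambda_1(\nu_0).$$
Equality holds if and only if there are $h\in\Diff^\infty(\TT^d)$ and $v_i\in\TT^d$ with $h\circ f_i\circ h^{-1}=A_i+v_i$ for all $i$.
\end{Theorem}

\begin{Remark}
The case $d=2$ is due to Brown and Shi \cite{BS}. They also allow dissipative and finitely smooth maps, which we do not treat. For $d\ge3$ the group need not contain any Anosov element. An example is given by the symmetric squares of two non-commuting positive matrices in $\SL(2,\ZZ)$.
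\end{Remark}

\section{Preliminary definitions and constructions}

Let $\Omega=(\supp\nu)^\NN$, with the product measure $\PP$ and the shift $\sigma$. The skew product $F(\omega,x)=(\sigma\omega,\omega_0x)$ preserves $\PP\times m$. Norms of linear maps are Hilbert--Schmidt unless marked otherwise. The positive constants $c,C$ may change from line to line.

\subsection{Entropy and volume growth}\label{sec:entropy}

Given $1\le k\le d-1$, write $J_n=J_n(\omega,x)=\wedge^kD_xf^n_\omega$ and
$$
L_k=\lim_{n\to\infty}\frac1n\,\EE\int\log\|J_n\|\,dm,\qquad
\chi_k=\limsup_{n\to\infty}\frac1n\,\EE\log\int\|J_n\|\,dm .
$$
Jensen's inequality gives $L_k\le\chi_k$. In all our theorems $m$ is ergodic, by Lemma \ref{lem:ergodic}. So the exponents are constant and $L_k=\lambda_1+\dots+\lambda_k$.

Let $s(\omega,n,\epsilon)$ be the largest cardinality of an $(n,\epsilon)$-separated set along $\omega$. By definition
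$$\htop(\nu)=\lim_{\epsilon\to0}\limsup_{n\to\infty}\frac1n\,\EE\log s(\omega,n,\epsilon),$$
and $h_m(\nu)$ is the fiber entropy of $\PP\times m$. We use the following known results.
\begin{itemize}
\item $\htop(\nu)$ is the supremum of the fiber entropies of ergodic $F$-invariant measures projecting to $\PP$ \cite{LW}.
\item The fiber entropy of such a measure is at most the sum of its positive exponents \cite{BB}. Equality holds for $\PP\times m$ \cite{LY}.
\item (Yomdin's estimate \cite{Yo,KY}.) For each $\eta>0$ there is $\epsilon>0$ such that ${\rm vol}_k(f^n_\omega D)\le Ce^{\eta n}s(\omega,n,\epsilon)$, uniformly in $n$, $\omega$, and $D$ in a $C^\infty$-bounded family of $k$-discs.
\end{itemize}
Integrating the last estimate over the coordinate $k$-discs of a finite atlas gives
\begin{equation}\label{eq:chain}
L_k\le\chi_k\le\htop(\nu).
\end{equation}

\subsection{Consequences of a gap}

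Call a family of random variables $Z\ge1$ \emph{good} if $\EE Z^\tau$ is uniformly bounded for some $\tau>0$. Products and powers of good families are good, and their logarithms are bounded in $L^2(\PP)$.

\begin{Lemma}\label{lem:gap}
Suppose that $\nu$ has a gap in dimension $k$. For every $x$ and almost every $\omega$ there is a unit decomposable $k$-covector $\alpha=\alpha(\omega,x)$, defined up to sign, with the following property. There is a good family $Z=Z_{x,\xi}$, indexed by unit decomposable $\xi\in\wedge^kT_xM$, such that for all $n\ge0$,
\begin{gather}
|\alpha(\xi)|\ge Z^{-1},\qquad |J_n\xi|\ge Z^{-1}\|J_n\|,\label{eq:angle}\\
\Big\|\frac{J_n}{\|J_n\|}\mp\frac{J_n\xi}{|J_n\xi|}\otimes\alpha\Big\|\le Ze^{-cn}.\label{eq:rankone}
\end{gather}
\end{Lemma}

\begin{proof}
Let $V$ be the plane of $\xi$ and $\delta_n=\delta(f^n_\omega,V)$. By compactness, $\sup_V\EE\delta_N^\tau<1$ for small $\tau>0$. Submultiplicativity and independence give $\EE\delta_n^\tau\le Ce^{-cn}$. So $Z_0=\sup_ne^{cn}\delta_n$ is good, after decreasing $c$.

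With respect to $V\oplus V^\perp$ and $Df^n_\omega V\oplus(Df^n_\omega V)^\perp$, write
$$
D_xf^n_\omega=\begin{pmatrix}a_n&0\\0&b_n\end{pmatrix}\begin{pmatrix}I&s_n\\0&I\end{pmatrix}.
$$
Then $s_0=0$ and $s_{n+1}-s_n=a_n^{-1}O(1)b_n=O(\delta_n)$. Thus $s_n$ has a limit $s_\infty$, and $\|s_n-s_\infty\|\le CZ_0e^{-cn}$. On $\wedge^{k-j}V\otimes\wedge^jV^\perp$ the diagonal factor has norm at most $C|\det a_n|\delta_n^j$. Since $|\det a_n|=|J_n\xi|$, we get
$$
\frac{J_n}{|J_n\xi|}=\frac{J_n\xi}{|J_n\xi|}\otimes\tilde\alpha+O(Z_0^{2k}e^{-cn}),
$$
where $\tilde\alpha$ is the pullback of the volume form of $V$ by $(I,s_\infty)\colon T_xM\to V$. We have $\tilde\alpha(\xi)=1$ and $1\le|\tilde\alpha|\le CZ_0^k$. So $\alpha=\tilde\alpha/|\tilde\alpha|$ satisfies the estimates. Up to sign it does not depend on $\xi$, because $\alpha\otimes\alpha=\lim J_n^*J_n/\|J_n\|^2$.
\end{proof}

By \eqref{eq:rankone}, $\lambda_k>\lambda_{k+1}$, and any two $k$-planes $V,V'$ at the same point satisfy
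\begin{equation}\label{eq:sync}
\EE\,{\rm dist}(Df^n_\omega V,Df^n_\omega V')\le Ce^{-cn}.
\end{equation}
By \eqref{eq:angle}, the $(d-k)$-plane $\ker\alpha(\omega,x)$ is almost surely transverse to any fixed $k$-plane.

The line $\RR\alpha$ is equivariant. Thus $\alpha(F^n(\omega,x))\circ J_n=\pm e^{\varphi_n}\alpha(\omega,x)$, where $\varphi_n$ is the $n$-th Birkhoff sum of a bounded function $\varphi$ on $\Omega\times M$. We have
$$|\alpha(F^n(\omega,x))(J_n\xi)|\le e^{\varphi_n}\le\|J_n\|.$$
Apply \eqref{eq:angle} at time $0$, and conditionally at time $n$. Uniformly in $n,x,\xi$, this gives
\begin{equation}\label{eq:L2}
\EE\big(\log|J_n\xi|-\log\|J_n\|\big)^2+\EE\big(\varphi_n-\log\|J_n\|\big)^2\le C.
\end{equation}

Now suppose that there is a gap in dimension $d-1$, and put
$$
B_n=(D_xf^n_\omega)^{-1},\qquad Q_n=B_nB_n^*/\|B_n\|^2 .
$$
Since volume is preserved, $\wedge^{d-1}Df^n_\omega$ is identified, up to sign, with the action $\zeta\mapsto\zeta B_n$ on covectors. Then $\alpha$ becomes a unit vector $\pm e(\omega,x)\in T_xM$, which spans the Oseledets line of the simple exponent $\lambda_d$. For unit covectors $\zeta$ and small $\tau>0$,
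\begin{gather}
\EE\|Q_n-e\otimes e\|^2\le Ce^{-cn},\qquad \PP(|\zeta(e)|\le\eta)\le C\eta^\tau\quad(\eta>0),\label{eq:e}\\
\EE|\zeta B_n|^{-\tau}\le Ce^{-cn}.\label{eq:coexp}
\end{gather}
The first line follows from Lemma \ref{lem:gap}. For the second, take $V=\ker\zeta$ in its proof. Then $|\zeta B_n|^{-1}=|b_n|$, and $|b_n|=|\det a_n|^{-1}\le\|a_n^{-1}\|_{\rm op}^{d-1}$ gives $|b_n|^d\le\delta_n^{d-1}$.

\subsection{Algebraic hulls}\label{sec:hull}

A \emph{measurable frame} is a measurable family of isomorphisms $\Phi_x\colon\RR^d\to T_xM$ with $|\det\Phi_x|=1$. If $\Gamma$ is ergodic, there are a real algebraic group $G\subset\{|\det|=1\}$, called the algebraic hull, and a measurable frame such that:
\begin{itemize}
\item $a(f,x):=\Phi_{fx}^{-1}D_xf\,\Phi_x$ belongs to $G$ for all $f\in\Gamma$ and almost all $x$;
\item every $\Gamma$-invariant measurable subbundle of a tensor bundle is given, in this frame, by a constant $G$-invariant subspace.
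\end{itemize}
See \cite[\S9.2]{Zi}. The second property follows from the minimality of $G$ and the cocycle reduction lemma \cite[\S5.2]{Zi}. We also need a standard consequence of Furstenberg's lemma.

\begin{Lemma}\label{lem:furst}
Suppose that $\Gamma$ is ergodic on $M\times M$ and acts projectively on a real projective space. Then every equivariant measurable map $\theta$ from $M$ to that space is essentially constant. The same holds for equivariant maps to finite $\Gamma$-sets.
\end{Lemma}

\begin{proof}
In the finite case, $\{\theta(x)=\theta(y)\}$ is invariant and has positive measure, so it has full measure.

In the projective case, consider the subspaces of least dimension that have positive $\theta_*m$-measure. They intersect in null sets, so each has a finite orbit. By ergodicity and the finite case there is only one, and it has full measure. No proper subspace of it is charged, so $\Gamma$ acts on it through a compact group \cite[\S3.2]{Zi}. For an invariant metric, the function ${\rm dist}(\theta(x),\theta(y))$ is essentially constant. It takes arbitrarily small values on sets of positive measure, so it vanishes.
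\end{proof}

\section{Statement of results}

We call $\nu$ \emph{irreducible} if $TM$ has no proper nonzero $\Gamma$-invariant subbundle that is measurable with respect to $m$. The following is our main result.

\begin{Theorem}\label{thm:main}
Let $1\le k\le d-1$. Suppose that $\nu$ is irreducible and has gaps in dimensions $k$ and $d-1$. The following are equivalent.
\begin{enumerate}
\item[(a)] $L_k=\chi_k$.
\item[(b)] The sequence
$$\Sigma_n=\EE\iint\big(\log\|J_n(\omega,x)\|-\log\|J_n(\omega,y)\|\big)^2\,dm(x)\,dm(y)$$
is bounded.
\item[(c)] There are a measurable frame $\Phi$ and a homomorphism $\rho\colon\Gamma\to\GL(d,\RR)/\{\pm I\}$ such that
\begin{equation}\label{eq:frame}
D_xf\,\Phi_x=\pm\Phi_{fx}\,\rho(f)\qquad\text{for all $f\in\Gamma$ and almost all $x$.}
\end{equation}
\item[(d)] The walk is homogeneous.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{thm:entropy}
Under the same hypotheses, suppose that $\lambda_k\ge0\ge\lambda_{k+1}$. Then $h_m(\nu)=\htop(\nu)$ if and only if the walk is homogeneous.
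\end{Theorem}

\begin{Remark}
Irreducibility excludes skew products like those of de la Llave \cite{dlL}, whose Jacobians are constant although they are not smoothly linearizable. It is automatic if $\check\nu$ has a gap in dimension $1$; see Lemma \ref{lem:irred}.
\end{Remark}

Section \ref{sec:mixing} establishes mixing. In Section \ref{sec:variance} we prove (a)$\Rightarrow$(b), by reweighting volume with a small power of the Jacobian. In Section \ref{sec:frame} we use the independence of past and future to prove (b)$\Rightarrow$(c). Sections \ref{sec:smooth} and \ref{sec:final} show that the frame is smooth and identify $M$.

\section{Mixing of the two-point motion}\label{sec:mixing}

In this section we assume only a gap in dimension $d-1$. The first lemma is a finite-time substitute for strong stable manifolds and their absolute continuity.

\begin{Lemma}\label{lem:cutoff}
For every $\epsilon>0$ there are $K=K_\epsilon$ and Lipschitz functions $\kappa_n(\omega,\cdot)\colon M\to[0,1]$ such that $\PP(\kappa_n(\omega,x)=1)\ge1-\epsilon$ for all $n$ and $x$, and almost everywhere
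$$
|\Div(\kappa_nQ_n)|\le K,\qquad \kappa_n\big|Q_n\nabla\log\|B_n\|\big|\le K,\qquad \kappa_n\|Df^n_\omega\,Q_n\|\le Ke^{-cn}.
$$
\end{Lemma}

\begin{proof}
Let $x_j=f^j_\omega x$, and let $B_{ij}\colon T_{x_j}M\to T_{x_i}M$ be the inverse of the derivative from time $i$ to time $j$. For a small $\gamma>0$, let $R=R_n(\omega,x)\ge1$ be the maximum of the numbers
$$
e^{-\gamma j}\frac{\|B_{ij}\|\,\|B_{jl}\|}{\|B_{il}\|},\qquad \frac{e^{3\gamma j}}{\|B_{0j}\|}\qquad(0\le i\le j\le l\le n).
$$
Given the first $j$ letters, choose a unit covector $\zeta$ with $|\zeta B_{ij}|\ge d^{-1/2}\|B_{ij}\|$. Apply \eqref{eq:angle} to $\zeta B_{ij}$ at time $j$. This shows that $\sup_l\|B_{ij}\|\|B_{jl}\|/\|B_{il}\|$ is good. With \eqref{eq:coexp} and a union bound over $i\le j$, we obtain $\PP(R>r)\le Cr^{-\tau}$ uniformly in $n$ and $x$, provided $\gamma$ is small.

Consider a vector $Y=B_nu/\|B_n\|$ with $|u|\le1$. Then
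\begin{equation}\label{eq:Y}
|Df^j_\omega Y|\le\|B_{jn}\|/\|B_{0n}\|\le R^2e^{-2\gamma j}\qquad(0\le j\le n).
\end{equation}
Regard $B_{il}$ as a function of $x$ and use the pulled back Levi-Civita connections. The product rule gives
\begin{equation}\label{eq:YB}
\|\nabla_YB_{il}\|\le C\sum_{i\le j<l}\|B_{ij}\|\,\|B_{jl}\|\,|Df^j_\omega Y|\le CR^3\|B_{il}\|.
\end{equation}
Hence $\big|Y\log\|B_{il}\|\big|\le CR^3$, and $|Y\log R|\le CR^3$ almost everywhere. Every vector $Q_nv$ with $|v|\le1$ is of the form $Y$.

Choose an orthonormal frame $(u_b)$ near $x_n$ that is parallel at $x_n$. Then $Q_n=\sum_bY_b\otimes Y_b$ with $Y_b=B_nu_b/\|B_n\|$. The field $B_nu_b$ is the pullback of $u_b$ by a volume-preserving map, so its divergence vanishes at $x$. By \eqref{eq:YB},
$$\Div Q_n=\sum_b\big((\Div Y_b)Y_b+\nabla_{Y_b}Y_b\big)=O(R^3).$$
Finally take $\kappa_n=\kappa(R/r)$, where $r$ is large and $\kappa$ is a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.
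\end{proof}

Ergodicity of volume under gap hypotheses is proved in \cite{DDZ,BEFR}. We give a direct proof of the form we need.

\begin{Lemma}\label{lem:ergodic}
The diagonal action of $\Gamma$ on $(M\times M,m\times m)$ is ergodic.
\end{Lemma}

\begin{proof}
By \eqref{eq:e}, $\bar Q(x)=\EE\,e\otimes e$ is continuous and positive definite. Let $u$ be the indicator function of an invariant set, and let $\psi\colon M^2\to[0,1]$ be smooth. Then $\|u-\psi\circ(f^n_\omega\times f^n_\omega)\|_{L^1}=\|u-\psi\|_{L^1}$. For a smooth field $X(x,y)\in T_xM$, integration by parts in $x$ and Lemma \ref{lem:cutoff} give
$$
\Big|\iint u\,\langle\kappa_nQ_n,\nabla_xX\rangle\Big|\le K(1+e^{-cn}\|\nabla\psi\|_\infty)\|X\|_{L^1}+\|u-\psi\|_{L^1}\|\nabla_xX\|_\infty .
$$
Average over $\omega$, let $n\to\infty$, and then let $\psi\to u$. Now test with fields $b(y)X(x)$. We find that for almost every $y$, the function $u_y=u(\cdot,y)$ satisfies
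\begin{equation}\label{eq:weak}
\Big|\int u_y\,\langle\bar Q,\nabla X\rangle\,dm\Big|\le\epsilon\|\nabla X\|_{L^1}+K_\epsilon\|X\|_{L^1}
\end{equation}
for all rational $\epsilon>0$ and all $H^1$ vector fields $X$ on $M$.

Suppose that $u_y$ is not constant. By the density theorem and the connectedness of $M$, for every small $r$ there is a ball $D=B(x_r,r)$ on which $u_y$ has mean $1/2$. In normal coordinates its Euclidean mean is $c_r=1/2+o(1)$. Bogovskii's theorem \cite{Bo} provides $X\in H^1_0(D)$ solving the Euclidean equation $\Div(\bar Q(x_r)X)=u_y-c_r$, with
$$\|\nabla X\|_{L^2}+r^{-1}\|X\|_{L^2}\le Cm(D)^{1/2}.$$
Then \eqref{eq:weak} gives $1/4+o(1)\le C\epsilon+CK_\epsilon r$ as $r\to0$, which is false for small $\epsilon$. So $u$ does not depend on $x$. By symmetry it is constant.
\end{proof}

On $M^2$ put $\cP\psi=\EE\,\psi\circ(\omega_0\times\omega_0)$, and let $\cP^*$ be its $L^2$-adjoint. We use the Sobolev norms $\|U\|_s^2=\langle(1+\Delta)^sU,U\rangle$ with $\Delta\ge0$. Functions on $M$ are regarded as functions of the first variable. The next proposition and its proof are essentially due to DeWitt and Dolgopyat \cite{DD}.

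\begin{Proposition}\label{prop:spectral}
For some $s\in(0,1)$, the operator $\cP$ has spectral radius less than one on the mean-zero subspace of $H^s(M^2)$. Dually, so does $\cP^*$ on the mean-zero subspace of $H^{-s}(M^2)$.
\end{Proposition}

\begin{proof}
By convexity,
$$\|\cP^{*N}U\|_{-s}^2\le\EE\|U\circ(f^N_\omega\times f^N_\omega)^{-1}\|^2_{-s}=\langle PU,U\rangle,$$
where $P$ is a pseudodifferential operator with principal symbol $\EE|(\zeta B_N(x),\zeta'B_N(y))|^{-2s}$. Take $2s=\tau$ and $N$ large. By \eqref{eq:coexp}, this symbol is at most $\frac14|(\zeta,\zeta')|^{-2s}$. G\aa rding's inequality gives
$$\|\cP^{*N}U\|^2_{-s}\le\tfrac12\|U\|^2_{-s}+C\|U\|^2_{-s-1}.$$
So the essential spectral radius is less than one.

Suppose that $\cP\psi=z\psi$ with $0\ne\psi\in H^s\subset L^2$ and $|z|\ge1$. By strict convexity of $L^2$, $\psi$ is an eigenfunction of every generator. Lemma \ref{lem:ergodic} says that $\Gamma$ is weakly mixing on $M$. It is therefore weakly mixing on $M^2$, and $\psi$ is constant.
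\end{proof}

In particular $\cP^n\psi\to\int\psi$ in $L^2$ for every $\psi\in L^2$. The operator $(1+\Delta)^{-s}$ is a positive average of heat operators, so its kernel is nonnegative. For real $L^2$ functions this gives
\begin{equation}\label{eq:monotone}
|U|\le U'\ \Longrightarrow\ \|U\|_{-s}\le\|U'\|_{-s},\qquad\text{and hence}\qquad \int|\psi|\,U'\le\|\psi\|_s\|U'\|_{-s}.
\end{equation}

\section{Maximal growth and bounded fluctuations}\label{sec:variance}

\begin{Proposition}\label{prop:variance}
Suppose that $\nu$ has gaps in dimensions $k$ and $d-1$. If $L_k=\chi_k$, then $\sup_j\Sigma_j<\infty$.
\end{Proposition}

We reweight volume by the $t$-th power of the Jacobian. Over a block of length $j$ this gains about $t^2\Sigma_j$. The point is that the loss caused by the earlier reweighting is $O(t^2)$, uniformly in $j$.

\begin{proof}
Let $\hat m$ be the natural probability measure over $m$ on the bundle of tangent $k$-planes. Let $S_n(\omega,V)$ be the logarithm of the Jacobian of $Df^n_\omega|_V$, and fix $b$ with $|S_n|\le bn$. For small $t>0$ put
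$$
I_n(\omega)=\int e^{tS_n}\,d\hat m,\qquad \mu_n=I_n^{-1}\,(Df^n_\omega)_*\big(e^{tS_n}\hat m\big).
$$
The probability measure $\mu_n$ depends only on the first $n$ letters. It satisfies
\begin{gather}
I_{n+j}/I_n=\int e^{tS_j(\sigma^n\omega,\cdot)}\,d\mu_n,\label{eq:ratio}\\
e^{-2btj}(Df^j_{\sigma^n\omega})_*\mu_n\le\mu_{n+j}\le e^{2btj}(Df^j_{\sigma^n\omega})_*\mu_n.\label{eq:tilt}
\end{gather}
Below, $c$ and $C$ are independent of $t$, $n$ and $j$.

\medskip\noindent\emph{Step 1: the reweighted measures stay near volume.}
Let $q_n$ be the density of the projection of $\mu_n$ to $M$, and let $U_n(x,y)=\EE\,q_n(x)q_n(y)$. Fix $N$ such that $\cP^{*N}$ has norm at most $1/2$ on the mean-zero subspace of $H^{-s}$. By \eqref{eq:tilt} and independence, $0\le U_{n+N}\le e^{4btN}\cP^{*N}U_n$. Thus \eqref{eq:monotone} gives
$$
1+\|U_{n+N}-1\|^2_{-s}\le e^{8btN}\big(1+\tfrac14\|U_n-1\|^2_{-s}\big).
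$$
Since $|U_n-1|\le Ct$ for $n<N$, it follows that
\begin{equation}\label{eq:U}
\|U_n-1\|_{-s}\le C\sqrt t\qquad\text{for all }n.
\end{equation}

\noindent\emph{Step 2: decay of the drift.}
Put $g_i(V)=\EE(S_{i+1}-S_i)(\omega,V)-L_k$. These functions are smooth, and $g_{i+l}(V)=\EE g_i(Df^l_\omega V)$. We claim that
\begin{equation}\label{eq:drift}
\EE\int|g_i|\,d\mu_n\le Ce^{-ci}\qquad\text{for all }i,n\ge0.
\end{equation}
Let $\bar g_i(x)$ be the fiber average of $g_i$; its $C^1$ norm is at most $Ce^{Ci}$. By \eqref{eq:sync}, $|g_i-\bar g_i|\le Ce^{-ci}$. Hence $|g_{i+l}-\cP^l\bar g_i|\le Ce^{-ci}$ for all $l$. By \eqref{eq:L2}, the Ces\`aro means of $\int g_l\,d\hat m$ tend to zero. Therefore $|\int\bar g_i\,dm|\le Ce^{-ci}$, and
$$
|g_{i+l}|\le\Big|\cP^l\Big(\bar g_i-\int\bar g_i\,dm\Big)\Big|+Ce^{-ci}.
$$
Now \eqref{eq:monotone}, \eqref{eq:U} and Proposition \ref{prop:spectral} give $\EE\int|g_{i+l}|\,d\mu_n\le Ce^{Ci-cl}+Ce^{-ci}$. Taking $i$ to be a small fixed fraction of $i+l$ proves \eqref{eq:drift}.

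\medskip\noindent\emph{Step 3: the mean.}
By \eqref{eq:tilt} and \eqref{eq:drift}, for $n\ge1$,
$$
\Big|\EE\int g_i\,d\mu_n-\EE\int g_{i+1}\,d\mu_{n-1}\Big|\le Ct\,\EE\int|g_i|\,d\mu_n\le Cte^{-ci}.
$$
Iterate down to $\mu_0$ and use \eqref{eq:drift} there. This yields $|\EE\int g_i\,d\mu_n|\le Ce^{-ci}(t+e^{-cn})$. Summing over $i<j$, we get
\begin{equation}\label{eq:mean}
\EE\int S_j(\sigma^n\omega,\cdot)\,d\mu_n\ge jL_k-C(t+e^{-cn}).
\end{equation}

\noindent\emph{Step 4: the variance.}
The function $D_j(x,y)=\EE(\log\|J_j(\omega,x)\|-\log\|J_j(\omega,y)\|)^2$ is smooth and has integral $\Sigma_j$. A variance is half the mean square difference of two independent samples, and $\mu_n$ is independent of $\sigma^n\omega$. So \eqref{eq:L2} and \eqref{eq:U} give
\begin{equation}\label{eq:var}
\EE\Var_{\mu_n}S_j(\sigma^n\omega,\cdot)\ge\frac14\iint D_jU_n-C\ge\frac14\Sigma_j-C-C_j\sqrt t,
\end{equation}
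where $C_j$ does not depend on $t$ or $n$.

Let $\mu$ be a probability measure and $|S|\le bj$. The second derivative of $t\mapsto\log\int e^{tS}d\mu$ is the variance of $S$ under the reweighted measure. When $bjt\le1$, it is at least $e^{-2}\Var_\mu S$. With $c_0=e^{-2}/2$, Taylor's formula and \eqref{eq:ratio}, \eqref{eq:mean}, \eqref{eq:var} give
$$
\EE\log\frac{I_{n+j}}{I_n}\ge tjL_k-Ct(t+e^{-cn})+c_0t^2\Big(\frac14\Sigma_j-C-C_j\sqrt t\Big).
$$
On the other hand, $I_n\le(\int\|J_n\|\,dm)^t$ by concavity. Averaging over $n=0,j,2j,\dots$, we conclude that
$$
tj(\chi_k-L_k)\ge c_0t^2\Big(\frac14\Sigma_j-C-C_j\sqrt t\Big).
$$
The left side is zero. Divide by $t^2$ and let $t\to0$ with $j$ fixed. This gives $\Sigma_j\le4C$.
\end{proof}

\section{Measurable linearization of the derivative}\label{sec:frame}

In this section we assume the hypotheses of Theorem \ref{thm:main} and condition (b), and we prove (c).

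By (b) and \eqref{eq:L2}, the function $\varphi(\omega,x)-\int\varphi(\omega,\cdot)\,dm$ has Birkhoff sums bounded in $L^2(\PP\times m)$. It therefore equals $u-u\circ F$, where $u$ is any weak limit point of the Ces\`aro means of these sums. Define the quadratic form $\beta=e^{2u}\alpha^2$ on $\wedge^kT_xM$. Then
\begin{equation}\label{eq:beta}
\beta(F(\omega,x))\circ J_1=\theta(\omega)\,\beta(\omega,x),\qquad \theta(\omega)=\exp\Big(2\int\varphi(\omega,\cdot)\,dm\Big).
\end{equation}
The factor $\theta$ does not depend on $x$.

Adjoin an independent past $\omega^-=(\omega_i)_{i<0}$, so that $F$ becomes invertible. Let $\xi(\omega^-,x)$ be a unit $k$-vector spanning the sum of the Oseledets spaces of $\lambda_1,\dots,\lambda_k$. This space depends only on $\omega^-$ and $x$. By \eqref{eq:angle} and independence, $\beta(\omega,x)(\xi(\omega^-,x))>0$ almost surely.

\begin{Lemma}\label{lem:past}
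The following function does not depend on the future $\omega$:
$$
\ell(\omega^-,\omega,x,y)=\log\frac{\beta(\omega,x)(\xi(\omega^-,x))}{\beta(\omega,y)(\xi(\omega^-,y))}.
$$
\end{Lemma}

\begin{proof}
Let $F$ act diagonally on $(x,y)$. The factor $\theta$ in \eqref{eq:beta} cancels in the ratio, so
$$\ell\circ F-\ell=2\log|J_1\xi(\omega^-,y)|-2\log|J_1\xi(\omega^-,x)|.$$
Hence $\ell-\ell\circ F^{-n}$ depends only on $(\omega^-,x,y)$. Let $z,z'$ be random points with the same $(\omega^-,x,y)$ and independent futures. Then
$$\ell(z)-\ell(z')=\ell(F^{-n}z)-\ell(F^{-n}z').$$
Both points on the right have the invariant product law. They have the same position in $M^2$ and the same letters at all indices less than $n$. Approximate $\ell$ in measure by functions of $x$, $y$ and finitely many letters. This shows that the right side tends to zero in probability, so $\ell(z)=\ell(z')$.
\end{proof}

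Let $W_x$ be the smallest linear space containing $\beta(\omega,x)$ for almost every $\omega$. Let $W^0_x\subset W_x$ consist of the forms that vanish on $\xi(\omega^-,x)$ for almost every $\omega^-$. For $f\in\supp\nu$, conditioning on one letter gives $f^*W_{fx}\subset W_x$ and $f^*W^0_{fx}\subset W^0_x$. Since $f$ preserves $m$, the dimensions agree almost everywhere. So both fields are $\Gamma$-invariant.

In the frame of Section \ref{sec:hull}, these fields are constant $G$-invariant spaces $W^0\subset W$. Let $\pi\colon G\to\GL(W)$ be the natural representation.

\begin{Lemma}\label{lem:W}
There are a measurable map $x\mapsto\Psi_x\in\GL(W)$ and a homomorphism $\rho_0\colon\Gamma\to\GL(W)$ such that $\pi(a(f,x))=\Psi_{fx}\,\rho_0(f)\,\Psi_x^{-1}$.
\end{Lemma}

\begin{proof}
We first show that $W^0=0$. The group $G$ is irreducible on $\RR^d$, hence reductive. So $W=W^0\oplus W'$ with $W'$ invariant. The component $\beta^0$ of $\beta$ in $W^0$ also satisfies \eqref{eq:beta}. Iterating,
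$$
\beta^0=e^{2u-2u\circ F^n}\,\frac{\|J_n\|^2}{e^{2\varphi_n}}\;(\beta^0\circ F^n)\circ\frac{J_n}{\|J_n\|}.
$$
The scalar factor and the norm of $\beta^0\circ F^n$ are bounded in probability, by \eqref{eq:L2} and invariance of the measure. Thus \eqref{eq:rankone} shows that $\beta^0$ is a multiple of $\alpha^2$. Since $\beta^0(\xi)=0$ and $\alpha(\xi)\ne0$ almost surely, $\beta^0=0$. By the minimality of $W$ we get $W=W'$.

Now consider the smallest subspace of $W_x\oplus W_y$ that contains $(\beta(\omega,x),\beta(\omega,y))$ almost surely. It projects onto both factors. By Lemma \ref{lem:past}, each of its elements $(\beta_1,\beta_2)$ satisfies
$$\beta_1(\xi(\omega^-,x))=e^{\ell(\omega^-,x,y)}\beta_2(\xi(\omega^-,y))\qquad\text{for almost every }\omega^-.$$
As $W^0=0$, this subspace is the graph of an isomorphism. Fixing a typical $y$, we obtain $\Psi_x\in\GL(W)$ with $\beta(\omega,x)=\Psi_x\beta(\omega,y)$ almost surely.

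For $f\in\supp\nu$, let $f\omega$ be the word $(f,\omega_0,\omega_1,\dots)$. By \eqref{eq:beta}, the map $\Psi_x^{-1}\pi(a(f,x))^{-1}\Psi_{fx}$ sends $\beta(\omega,y)$ to $\theta(f\omega)\beta(f\omega,y)$ for almost every $\omega$. These vectors span $W$, so the map does not depend on $x$. The cocycle identity extends this to all of $\Gamma$.
\end{proof}

\begin{Lemma}\label{lem:kernel}
The kernel of $\pi$ is contained in $\{\pm I\}$.
\end{Lemma}

\begin{proof}
Let $\cA$ be the algebra of endomorphisms of $\RR^d$ that preserve $\ker\alpha'$ for every nonzero decomposable $k$-covector $\alpha'$ with $\alpha'^2\in W$. It contains $\ker\pi$ and is normalized by $G$. It suffices to show that $\cA=\RR I$.

Fix a typical $x$. The plane $E=\ker\alpha(\omega,x)$ is almost surely transverse to any given $k$-plane. So for any given subspace $U$, almost surely $\dim(E\cap U)=\max(0,\dim U-k)$. If $T\in\cA$ had rank $r$ with $0<r<d$, we would have
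$$
\dim TE=\min(d-k,r)>\max(0,r-k)=\dim(E\cap{\rm im}\,T).
$$
This contradicts $TE\subset E$. Hence $\cA$ is a division algebra, isomorphic to $\RR$, $\mathbb C$ or $\mathbb H$, and its automorphism group is compact.

Let $T\in\cA$. The matrices $gTg^{-1}$, $g\in G$, are bounded, so $|gTv|\le C|gv|$ for all $g\in G$ and all $v$. Take $v=\Phi_x^{-1}e(\omega,x)$ and $g=a(f^n_\omega,x)$, along return times to a set where $\Phi^{\pm1}$ is bounded. We find that $\Phi_xTv$ has exponent at most $\lambda_d$. This exponent is simple, so $Tv=\lambda v$ for some real $\lambda$. Then $T-\lambda I$ is a singular element of $\cA$, and it vanishes.
\end{proof}

\begin{proof}[Proof of {\rm(b)$\Rightarrow$(c)}]
By Lemma \ref{lem:W}, the map $x\mapsto\Psi_x^{-1}\pi(G)\in\GL(W)/\pi(G)$ is $\rho_0$-equivariant. The group $\pi(G)$ has finite index in its real Zariski closure $G'$. By Chevalley's theorem, $\GL(W)/G'$ embeds equivariantly in a projective space \cite[\S3.1]{Zi}. Applying both parts of Lemma \ref{lem:furst}, we see that the map is constant.

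Thus $\Psi_x=\pi(g_x)\Psi$, with $\Psi$ fixed and $g_x\in G$ measurable. Consequently $\pi(g_{fx}^{-1}a(f,x)g_x)$ does not depend on $x$. By Lemma \ref{lem:kernel}, the frame $\Phi_xg_x$ satisfies \eqref{eq:frame}.
\end{proof}

\section{Smoothness of the frame}\label{sec:smooth}

In this section $\nu$ is irreducible and has a gap in dimension $d-1$, and $\Phi,\rho$ satisfy \eqref{eq:frame}. Then $\rho(\Gamma)$ is irreducible on $\RR^d$. Also $\|\Phi_x^{-1}\|\le C\|\Phi_x\|^{d-1}$. Write $\rho_n=\rho(f^n_\omega)$, so that
\begin{equation}\label{eq:Bn}
B_n=\pm\Phi_x\,\rho_n^{-1}\,\Phi^{-1}_{f^n_\omega x}.
\end{equation}
Fix a set $\cK$ with $m(\cK)>0.99$ on which $\Phi^{\pm1}$ is bounded.

\subsection{Integrability}

The Fourier argument in the next proof is modeled on the velocity averaging lemma of \cite{GLPS}.

\begin{Proposition}\label{prop:Lp}
$\|\Phi\|\in L^p(m)$ for every $p<\infty$.
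\end{Proposition}

\begin{proof}
Put $w(x)=\log\|\Phi_x\|$ and $M_T=\{w>T\}$. We find a constant $C_1$ such that for every $\eta>0$,
\begin{equation}\label{eq:tail}
m(M_{T+C_1})\le\eta\,m(M_T)\qquad\text{for all large }T.
\end{equation}
This gives superexponential tails for $w$, and hence the proposition.

\medskip\noindent\emph{Step 1: smooth approximations of $w$.}
The function $w_n=\log\|B_n\|-\log\|\rho_n^{-1}\|$ is smooth in $x$. For each $n$ there is a typical point $x_0\in\cK$ with $\PP(f^n_\omega x_0\in\cK)>0.98$. Use \eqref{eq:Bn} and \eqref{eq:angle} at $x_0$. They show that each covector $\zeta$ of $\RR^d$ satisfies $|\zeta\rho_n^{-1}|\ge c|\zeta|\,\|\rho_n^{-1}\|$ with probability at least $0.9$, where $c$ is independent of $n$ and $\zeta$.

Apply this to the largest row of $\Phi_x$, and use \eqref{eq:Bn} at $x$. We obtain $C_0$ such that, for every $n$ and almost every $x$, on the event $f^n_\omega x\in\cK$:
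\begin{itemize}
\item $w_n\le w(x)+C_0$ always;
\item $w_n\ge w(x)-C_0$ outside a set of probability at most $0.1$.
\end{itemize}

Let $\vartheta\colon\RR\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Choose smooth $\psi_n\colon M\to[0,1]$ with $\psi_n\to1_\cK$ in $L^2$ and $|\nabla\psi_n|\le n$. Take $\kappa_n$ from Lemma \ref{lem:cutoff} with parameter $0.1$, and put
$$
g=\kappa_n\cdot\vartheta(w_n-T-C_0)\cdot\psi_n\circ f^n_\omega .
$$
The upper bound for $w_n$ and Lemma \ref{lem:cutoff} give
\begin{equation}\label{eq:g}
0\le g\le1_{M_T}+r_n,\qquad |\Div(gQ_n)|\le C(1_{M_T}+r_n).
\end{equation}
Here $r_n=|\psi_n-1_\cK|\circ f^n_\omega+ne^{-cn}$ tends to zero in $L^2(\PP\times m)$.

Let $C_1=2C_0+1$. On $M_{T+C_1}$, the lower bound for $w_n$ gives $\EE g\ge\cP^n1_\cK-0.2-\EE r_n$. Since $\cP^n1_\cK\to m(\cK)$ in $L^2$,
\begin{equation}\label{eq:lower}
\liminf_{n\to\infty}\|\EE g\|^2_{L^2}\ge\tfrac12m(M_{T+C_1}).
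\end{equation}

\noindent\emph{Step 2: averaging over directions.}
Let $\epsilon>0$. By \eqref{eq:e}, $x\mapsto e\otimes e$ is continuous with values in $L^2(\PP)$. So we can cover $M$ by finitely many small normal coordinate balls, with centers $x_a$, on which
$$\EE\|Q_n-e_a\otimes e_a\|^2\le\epsilon^2\quad\text{for large }n,\qquad e_a=e(\omega,x_a).$$
Choose smooth functions $\phi_a\ge0$ supported in these balls with $\sum\phi_a^2=1$, and put $g_a=\phi_ag$. In coordinates,
$$
\Div(g_a\,e_a\otimes e_a)=h_a+\Div R_a,\qquad h_a=\Div(g_aQ_n),\quad R_a=g_a(e_a\otimes e_a-Q_n).
$$
By \eqref{eq:g}, up to errors that vanish as $n\to\infty$,
$$
\sum_a\EE\|g_a\|_{L^2}^2\le Cm(M_T),\qquad \sum_a\EE\|R_a\|_{L^2}^2\le C\epsilon^2m(M_T),\qquad \sum_a\EE\|h_a\|_{L^2}^2\le C_\epsilon m(M_T).
$$
Here $C$ is independent of $\epsilon$, and both constants are independent of $T$.

The Fourier transforms satisfy $|\zeta(e_a)|\,|\hat g_a|\le|\hat h_a|+|\zeta|\,\|\hat R_a\|$. Split the expectation according to whether $|\zeta(e_a)|\le\delta|\zeta|$. By \eqref{eq:e} and the Cauchy--Schwarz inequality, for $|\zeta|\ge\Xi$,
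$$
|\EE\hat g_a|^2\le C\delta^\tau\,\EE|\hat g_a|^2+C\delta^{-2}\big(\Xi^{-2}\EE|\hat h_a|^2+\EE\|\hat R_a\|^2\big).
$$
For $|\zeta|<\Xi$ we use $|\EE\hat g_a|\le Cm(M_T)+o(1)$. Plancherel's theorem and \eqref{eq:lower} now give
$$
m(M_{T+C_1})\le\Big(C\delta^\tau+C\epsilon^2\delta^{-2}+C_\epsilon\delta^{-2}\Xi^{-2}+C_\epsilon\Xi^d\,m(M_T)\Big)\,m(M_T).
$$
Choose in turn $\delta$ small, $\epsilon$ small, $\Xi$ large and $T$ large. This proves \eqref{eq:tail}.
\end{proof}

\subsection{Continuity}

A matrix is \emph{proximal} if it has a unique eigenvalue of largest modulus and this eigenvalue is simple. Let $\cV\subset\RR^d\setminus\{0\}$ be the set of leading eigenvectors of proximal elements of $\rho(\Gamma)$.

\begin{Lemma}\label{lem:proximal}
The set $\cV$ is not contained in a finite union of proper subspaces.
\end{Lemma}

\begin{proof}
Fix a typical $x$. For almost every $\omega$, the orbit of $x$ visits $\cK$ infinitely often. By \eqref{eq:Bn} and \eqref{eq:rankone}, along a subsequence of these times $\rho_n^{-1}/\|\rho_n^{-1}\|$ converges to a rank one matrix $v\otimes\zeta$, where $v=\Phi_x^{-1}e(\omega,x)$. By irreducibility there is $g\in\rho(\Gamma)$ with $\zeta(gv)\ne0$. Then $\rho_n^{-1}g$ is eventually proximal, and its leading line tends to $\RR v$. So $v$ lies in the closure of $\cV$ almost surely. By \eqref{eq:e}, the law of $v$ charges no proper subspace.
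\end{proof}

\begin{Lemma}\label{lem:continuous}
The frame $\Phi$, taken up to sign, agrees almost everywhere with a continuous one.
\end{Lemma}

\begin{proof}
Fix $f\in\Gamma$ and $j\in\{1,2\}$. For some $b>0$, the function $x\mapsto\log\|\wedge^jD_xf^n\|$ is $e^{bn}$-Lipschitz. By Proposition \ref{prop:Lp}, for each $\epsilon>0$ the measure of $\{\|\Phi\|>e^{\epsilon n}\}$ decays faster than any exponential. So for large $n$, every ball of radius $e^{-bn}$ contains a typical point $y$ with $\|\Phi_y\|,\|\Phi_{f^ny}\|\le e^{\epsilon n}$. Hence
\begin{equation}\label{eq:uniform}
\log\|\wedge^jD_xf^n\|=\log\|\wedge^j\rho(f)^n\|+o(n)\qquad\text{uniformly in }x\in M.
\end{equation}

Suppose that $\rho(f)$ is proximal, with leading eigenvalue $\lambda$ and eigenvector $v$. Then $|\lambda|>1$. By \eqref{eq:uniform}, the ratio of the first two singular values of $D_xf^n$ grows exponentially, uniformly in $x$. By the theorem of Bochi and Gourmelon \cite{BG}, this implies that $f$ has a dominated splitting whose dominating bundle $E_f$ is a line field. This field is H\"older continuous \cite{CP}, and \eqref{eq:uniform} shows that it is uniformly expanded at rate $\log|\lambda|$.

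Under $f^{-1}$, vectors outside $E_f$ have lower exponential growth rate strictly greater than $-\log|\lambda|$. On the other hand $|Df^{-n}\Phi_xv|=|\lambda|^{-n}|\Phi_{f^{-n}x}v|$. By recurrence, $E_f(x)=\RR\Phi_xv$ almost everywhere.

By Lemma \ref{lem:proximal}, there are $v_0,\dots,v_d\in\cV$, any $d$ of which are independent. Let $E_0,\dots,E_d$ be the corresponding line fields. Let $D(x)$ be the volume spanned by unit vectors in a chosen $d$ of them. The function $D$ is H\"older continuous, and $D\ge c\|\Phi\|^{-d}$ almost everywhere. So $1/D$ lies in every $L^p$, and $D$ cannot vanish anywhere.

Thus the lines $E_i(x)$ form a projective frame at every point. Up to sign, there is a unique volume-preserving linear map sending each $\RR v_i$ to $E_i(x)$. It depends continuously on $x$ and equals $\pm\Phi_x$ almost everywhere.
\end{proof}

\subsection{Higher regularity}

Let $\hat M=\{(x,\pm\Phi_x)\}$. This is a compact, possibly disconnected, double cover of $M$. It carries a continuous frame, which we still call $\Phi$. For $f\in\Gamma$ and either representative of $\rho(f)$, there is a lift $\hat f$ with $D\hat f\,\Phi=(\Phi\circ\hat f)\,\rho(f)$ everywhere.

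The use of many invariant foliations and of wavefront sets in the next proof follows ideas of \cite{GHS,FKS}.

\begin{Proposition}\label{prop:smooth}
The frame $\Phi$ is $C^\infty$ on $\hat M$.
\end{Proposition}

\begin{proof}
Let $\rho(f)$ be proximal with leading eigenvector $v$. Choose its sign so that the leading eigenvalue is $\lambda>1$. The continuous field $X=\Phi v$ satisfies $\hat f_*X=\lambda X$ and spans the strong unstable bundle of $\hat f$. This bundle is uniquely integrable, with uniformly $C^\infty$ leaves \cite{HPS}. Put $\psi=\log\|D\hat f|_{\RR X}\|$. For $x,y$ in the same leaf,
$$
\log|X(y)|-\log|X(x)|=\sum_{j\ge1}\big(\psi(\hat f^{-j}y)-\psi(\hat f^{-j}x)\big).
$$
The function $\psi$ is uniformly smooth along leaves, and the leafwise derivatives of $\hat f^{-j}$ of each order decay exponentially. So $X$ is uniformly $C^\infty$ along leaves. In particular it has a unique flow.

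This flow preserves volume. Indeed, let $\tilde X$ be smooth with $|\tilde X-X|\le\epsilon$. Since $\|D\hat f^n\|\le C\lambda^n$, the field $\lambda^{-n}\hat f^n_*\tilde X$ is within $C\epsilon$ of $X$. Its divergence is at most $\lambda^{-n}\|\Div\tilde X\|_\infty$ in absolute value. So $X$ is a uniform limit of smooth fields whose divergences tend uniformly to zero. By uniqueness, their flows converge to the flow of $X$.

It follows that $\int Xg\,dm=0$ whenever $g$ is bounded and is $C^1$ along orbits with bounded derivative. Work in a chart in which $m$ is Lebesgue measure, and suppose that $\zeta_0(X(x_0))\ne0$. Let $g$ be supported near $x_0$ and uniformly smooth along orbits. For $\zeta$ in a small cone around $\zeta_0$,
$$
\int g\,e^{-i\zeta\cdot x}\,dx=\int X\Big(\frac{g}{i\zeta(X)}\Big)e^{-i\zeta\cdot x}\,dx .
$$
Iterating shows that $\hat g$ decays faster than any power in this cone. Take for $g$ a smooth cutoff times a component of $X$. We conclude that $(x_0,\zeta_0)$ is not in the wavefront set of $X$.

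Now fix any $x_0$ and $\zeta_0\ne0$. The vectors $v\in\RR^d$ for which $(x_0,\zeta_0)$ is not in the wavefront set of $\Phi v$ form a linear subspace $U$. We have shown that $\cV\subset U\cup\ker(\zeta_0\Phi_{x_0})$. By Lemma \ref{lem:proximal}, $U=\RR^d$. So every $\Phi v$ has empty wavefront set, and is therefore smooth.
\end{proof}

\section{Simultaneous linearization}\label{sec:final}

\subsection{Random walks on closed manifolds}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have proved (a)$\Rightarrow$(b)$\Rightarrow$(c). Affine maps of $H/\Lambda$ have constant derivatives in a right-invariant frame, so (d)$\Rightarrow$(a).

Assume (c). By Proposition \ref{prop:smooth}, the frame is smooth up to sign. Define $c_x\in{\rm Hom}(\wedge^2\RR^d,\RR^d)$, up to sign, by
$$[\Phi u,\Phi v](x)=\Phi_x\,c_x(u,v).$$
The map $x\mapsto[1:c_x\otimes c_x]$ is continuous and $\rho$-equivariant. By Lemma \ref{lem:furst} it is constant. So on the universal cover $\tilde M$ the frame has constant structure constants. Its fields are complete and span a $d$-dimensional Lie algebra $\mathfrak h$. They integrate to a simply transitive action of the simply connected group $H$. Thus we may identify $\tilde M$ with $H$, and $\Phi$ with a right-invariant frame.

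A lift of $f\in\Gamma$ has constant derivative $\pm\rho(f)$ in this frame. This matrix is an automorphism of $\mathfrak h$, and the lift has the form $g\mapsto\tau(g)g_0$, where $\tau$ is the corresponding automorphism of $H$. The radical and the derived algebra of $\mathfrak h$ are invariant under $\rho(\Gamma)$. By irreducibility, $\mathfrak h$ is abelian or semisimple. In the second case, a power of each $\rho(f)$ preserves every simple ideal, so $\cV$ lies in the union of these ideals. By Lemma \ref{lem:proximal}, $\mathfrak h$ is simple.

Deck transformations have derivative $\pm I$. The matrix $-I$ is an automorphism only if $\mathfrak h$ is abelian, and then $g\mapsto-g+g_0$ has a fixed point. So all deck transformations are right translations, and $M=H/\Lambda$ for a cocompact lattice $\Lambda$. Finally, write the lift of $f$ as $g\mapsto g_0\tau_f(g)$, where $\tau_f(g)=g_0^{-1}\tau(g)g_0$. It normalizes the deck group, so $\tau_f(\Lambda)=\Lambda$. This proves (d).
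\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
The entropy formula gives $h_m(\nu)=L_k$. If this equals $\htop(\nu)$, then $L_k=\chi_k$ by \eqref{eq:chain}, and Theorem \ref{thm:main} applies. Conversely, for a homogeneous walk all ergodic invariant measures over $\PP$ have the same exponents. So the results quoted in Section \ref{sec:entropy} give $\htop(\nu)=L_k$.
\end{proof}

\begin{Lemma}\label{lem:irred}
If $\nu$ has a gap in dimension $d-1$ and $\check\nu$ has a gap in dimension $1$, then $\nu$ is irreducible.
\end{Lemma}

\begin{proof}
Let $U$ be a nonzero invariant measurable subbundle. By \eqref{eq:angle} for $\check\nu$, every nonzero vector at a typical point grows almost surely at the top rate of $\check\nu$, which is $-\lambda_d$. The exponents of $\nu$ on $U$ are the negatives of those of $\check\nu$ on $U$. So $\lambda_d$ is one of them. Since it is simple, $e(\omega,x)\in U(x)$ almost surely. By \eqref{eq:e}, $U=TM$.
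\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:surface} and \ref{thm:higher}]
The exponents sum to zero, so $\lambda_k\ge0\ge\lambda_{k+1}$ for some $1\le k\le d-1$. Apply Lemma \ref{lem:irred} and Theorem \ref{thm:entropy}. When $d=2$ the group $H$ is $\RR^2$, because no simple Lie algebra has dimension two.
\end{proof}

\subsection{Random perturbations of automorphisms}

\begin{Lemma}\label{lem:linear}
Suppose that the derivatives of a walk $\nu_0$ are constant in a smooth frame, and that they generate a strongly irreducible group containing a proximal matrix. Then $\nu_0$ and $\check\nu_0$ have gaps in dimensions $1$ and $d-1$. If the group is Zariski dense in $\SL(d,\RR)$, they have gaps in all dimensions.
\end{Lemma}

\begin{proof}
We use three classical facts; see \cite{BQ2}. An irreducible semigroup contains a proximal element if its real Zariski closure does (Goldsheid--Margulis). For a strongly irreducible random product $A^{(n)}$, the quantity $\frac1n\EE\log|A^{(n)}v|$ tends to $\lambda_1$ uniformly over unit vectors $v$ (Furstenberg). If the semigroup also contains a proximal element, then $\lambda_1>\lambda_2$ (Guivarc'h--Raugi).

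The Zariski closure of a semigroup of invertible matrices is a group. So these facts apply to the given matrices, their inverses, and the transposes of both. Since
$$\delta(A^{(n)},\RR v)\le\|\wedge^2A^{(n)}\|/|A^{(n)}v|^2,$$
each of the four walks has a gap in dimension $1$. A gap in dimension $1$ for the inverse transposes is a gap in dimension $d-1$. In the Zariski dense case, apply the same argument to $\wedge^k\RR^d$ and use $\delta(A,V)\le\delta(\wedge^kA,\wedge^kV)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
Positive matrices are proximal. By Lemma \ref{lem:linear}, the openness of gaps and Lemma \ref{lem:irred}, the measure $\nu$ satisfies the hypotheses of Theorem \ref{thm:main} with $k=1$.

Each matrix $D_xf^n_\omega$ has positive entries, so its norm is comparable to the sum of its entries. Its integral over $\TT^d$ is the linear part $A^{(n)}$ of $f^n_\omega$. Hence $\int\|D_xf^n_\omega\|\,dx$ is comparable to $\|A^{(n)}\|$, with constants depending only on $d$. Therefore
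$$\lambda_1(\nu)=L_1\le\chi_1=\lambda_1(\nu_0).$$

If equality holds, the walk is homogeneous with $\Lambda\cong\ZZ^d$. A simple Lie group has no infinite abelian lattice, by the Borel density theorem. So $H=\RR^d$. After composing $h$ with a linear isomorphism, we may assume that $h$ is a diffeomorphism of $\TT^d$ acting trivially on $\pi_1$. Then the affine map $h\circ f_i\circ h^{-1}$ has linear part $A_i$. The converse holds because a smooth conjugacy preserves the growth rate of derivatives.
\end{proof}

\end{document}
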